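\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{global-theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eop}{\ \hfill $\Box$\medskip}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\Xx}{{\mathcal X}}
\newcommand{\Zz}{{\mathcal Z}}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\Xb}{\overline{X}}
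\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Rank three representations]{Rank three representations of quasiprojective fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Zariski-dense representations $\pi_1(X)\to SL(3,\cc)$ with quasi-unipotent monodromy at infinity, for $X$ a smooth complex quasiprojective variety. Each comes from an orbicurve, from a Shimura stack uniformized by a product of $2$-balls, or from the twisted cohomology of an elliptic curve with coefficients in a finite local system having three reflection points. The last case has no analogue in rank two.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected complex quasiprojective variety, with a projective compactification $\Xb$ whose boundary $D$ has simple normal crossings. Corlette and Simpson \cite{CS} proved that a Zariski-dense representation $\pi_1(X)\to SL(2,\cc)$ with quasi-unipotent monodromy around $D$ comes either from a curve or from a Shimura stack uniformized by a polydisk. The first question at the end of their paper asks for a classification in rank three. We give one here, under the same hypotheses.

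Call a rank three local system {\em essential} if its projective monodromy is Zariski-dense in $PGL(3,\cc)$ and does not factor through a map from $X$ to an orbicurve. There are two sources of essential local systems.

The first is the expected one. Take a CM field $L$ and a projective $\Oo_L$-module of rank three with a nondegenerate skew-hermitian form. The construction of \cite[\S 9]{CS} gives a moduli stack of abelian varieties uniformized by a product of complex $2$-balls. We call it a {\em ball Shimura stack}. It has a tautological rank three local system for each embedding of $L$.

For the second, take an elliptic curve $E$ with distinct points $x_1,x_2$ and $x_3=0$. A {\em finite reflection system} is a local system $F$ on $E-\{x_1,x_2,x_3\}$, of any rank, given by matrices satisfying
$$
T_1T_2T_1^{-1}T_2^{-1}R_1R_2R_3=1,\qquad {\rm rank}(R_i-1)=1,
$$
and generating a finite irreducible group. Let $j$ be the inclusion of the punctured curve. For $\chi$ in the torus $\Char(E)={\rm Hom}(\pi_1(E),\cc^*)$, the space
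$$
V_{F,\chi}=H^1(E,j_*F\otimes\chi)
$$
has dimension three. As $x_1$ and $x_2$ move, these spaces form a local system on a Hurwitz surface $H$, which is a finite etale covering of the space of pairs $(x_1,x_2)$. We call it an {\em elliptic hypergeometric system}. When $F$ has rank one its periods are Riemann--Wirtinger integrals \cite{MaW}, \cite{GP}.

\begin{global-theorem}\label{main}
Let $\rho:\pi_1(X)\to SL(3,\cc)$ be Zariski-dense, with quasi-unipotent monodromy at infinity. Then at least one of the following holds.
\begin{enumerate}
\item[(1)] $\rho$ projectively factors through an orbicurve.
\item[(2)] $\rho$ is the pullback of a tautological representation by a map from $X$ to a ball Shimura stack.
\item[(3)] There are a finite reflection system $F$, a character $\chi$, a dominant generically finite map $Y\to X$ and a dominant map $Y\to H$, such that $\rho$ and $V_{F,\chi}$ become projectively isomorphic on $Y$.
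\end{enumerate}
\end{global-theorem}

Every finite reflection system really occurs, and rigidity decides between the cases as follows.

\begin{global-theorem}\label{second}
{\rm (a)} Let $F$ be any finite reflection system. The $V_{F,\chi}$ are quasi-unipotent at infinity, and are essential for $\chi$ in a dense Zariski open set. The map $\chi\mapsto\pp V_{F,\chi}$ is finite-to-one. In particular case {\rm (3)} cannot be omitted.

{\rm (b)} Let $\rho:\pi_1(X)\to SL(3,\cc)$ be essential and quasi-unipotent at infinity. In the moduli space of representations with the same eigenvalues at infinity, every component through $\rho$ has dimension $0$ or $2$. If $\rho$ is rigid, it falls under case {\rm (2)}.

{\rm (c)} With no hypothesis at infinity, every essential representation into $SL(3,\cc)$ lies in the Zariski closure of the set of those falling under case {\rm (2)}.
\end{global-theorem}

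Here {\em rigid} is meant as in \cite{CS}: there are no nontrivial deformations preserving the conjugacy classes at infinity.

The closest earlier result is that of Langer and Simpson \cite{LS}. For projective $X$, they show that a rigid integral irreducible representation into $SL(3,\cc)$ is of geometric origin, and that an essential one cannot be a variation of Hodge structure of type $(1,1,1)$. Esnault and Groechenig \cite{EG} prove integrality in the cohomologically rigid case. Meng and Wu \cite{MeW} extend the conclusion of \cite{LS} to privileged local systems, again on projective varieties. For nonrigid representations, Zuo's theorem \cite{Zuo} gives a factorization through some variety of dimension at most two; see \cite{CDY} for factorization on quasiprojective varieties. Theorem \ref{main} identifies the surfaces and the local systems on them. In rank two, the hypothesis at infinity was removed by Loray, Pereira and Touzet \cite{LPT}. In rank three we obtain only Theorem \ref{second}(c) in that direction.

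Most of the proof concerns a positive-dimensional component $M$ of the moduli space whose general point is essential. In \S\ref{sec-higgs} and \S\ref{sec-dim} we show that its nilpotent cone consists of variations of Hodge structure, and deduce from the geometry of triple coverings that $\dim M=2$. The de Rham model of $M$ is then birational to the space of rank one connections on an elliptic curve. Fourier transformation of the universal family produces $F$ in \S\ref{sec-fourier}. Finiteness of its monodromy, and integrality of the isolated points, come from $\ell$-adic companions in \S\ref{sec-int}.

Several ideas are borrowed. We use Miranda's coordinates for triple coverings \cite{Mi}, a maximal rank argument in the manner of Siu and Carlson--Toledo \cite{CT}, and the counting argument of \cite{EG}. Lemma \ref{halphen} is a form of the classical method of differential invariants. The link between hyperk\"ahler geometry and Fourier transforms of holonomic modules is suggested by \cite{Sch}. Large monodromy for general twists, which we check by hand in our case, is studied in \cite{LaS}.

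\section{Factorization}\label{sec-factor}

By VHS we mean a polarizable complex variation of Hodge structure. Flat bundles carry their regular singular algebraic structure. Nothing on a curve is essential, so we assume $\dim X\geq 2$.

\begin{lemma}\label{factor}
Let $\rho:\pi_1(X)\to PGL(3,\cc)$ be a representation.

{\rm (a)} If $X'\to X$ is dominant and generically finite, $\rho$ is essential if and only if its pullback is.

{\rm (b)} If $\rho$ is essential, it is Zariski-dense on each component of the general fiber of any nonconstant rational map to a curve.

{\rm (c)} There are finitely many smooth curves in $X$, independent of $\rho$, such that $\rho$ is essential if and only if it is Zariski-dense on all of them. Hence being essential is a Zariski open condition, invariant under ${\rm Aut}(\cc)$.
\end{lemma}
{\em Proof:}
Part (a) is \cite[Lemmas 3.5, 3.6]{CS}, whose proofs do not depend on the rank; see also the appendix of \cite{LS}. For (b), take the Stein factorization and shrink $X$. The group of the fiber is then normal, so its image is trivial or dense. In the first case $\rho$ factors.

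There are finitely many surjections from $X$ to hyperbolic orbicurves \cite[Proposition 2.8]{CS}. For (c), take a general complete intersection curve in $X$, and one in a component of the general fiber of each of these maps. Zariski density in a semisimple group is an open condition \cite[\S 8]{AB}.
\eop

\begin{lemma}\label{halphen}
Let $G$ be $PGL(2,\cc)$ or $PGL(3,\cc)$, acting transitively on a surface $Z$, and let $\tau:\pi_1(X)\to G$ be Zariski-dense. Suppose that a rational section of the associated flat $Z$-bundle has a developing map of generic rank one. Then the foliation by fibers of that map has a nonconstant rational first integral.
\end{lemma}
{\em Proof:}
Near a general point, the developing map has for image a smooth germ of curve $c\subset Z$. By analytic continuation, the subspace of ${\rm Lie}(G)$ consisting of fields tangent to $c$ is invariant under $\tau$. It is proper by transitivity, hence zero. Thus, for some $m$, no nonzero element of ${\rm Lie}(G)$ is tangent to $c$ to order $m$ at the chosen point.

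Lift $c$ to the variety of $m$-jets of unparametrized curves in $Z$. The translates of the lift sweep out a set of dimension $\dim G+1$. The jet of our section is an equivariant rational map from the principal $G$-bundle over $X$ to this variety, and its image contains that set. By Rosenlicht's theorem, the closure of the image carries a nonconstant invariant rational function. It descends to the required function on $X$.
\eop

\begin{corollary}\label{types}
An essential rank three VHS with quasi-unipotent monodromy at infinity is either unitary, or has Hodge numbers $(1,2)$ or $(2,1)$ and a period map of generic rank two.
\end{corollary}
{\em Proof:}
The Hodge filtration is algebraic, and has no gaps by irreducibility. In any other case, one of its steps is a line or a plane whose developing map to $\pp^2$ has rank one. That step is flat along the fibers of the first integral, contrary to Lemma \ref{factor}(b).
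\eop

We also need a vanishing statement. Let $z$ be a nonconstant holomorphic map from the universal covering of $X$ to $\pp^1$, equivariant for a Zariski-dense $\tau:\pi_1(X)\to PGL(2,\cc)$. Say that a VHS $W$ with unipotent local monodromy is {\em of degree $n$ over $z$} if its projective monodromy is ${\rm Sym}^n\tau$, and its Hodge filtration $F^n\subset\dots\subset F^0$ is the osculating flag of the rational normal curve at $z$.

\begin{lemma}\label{vanishing}
Suppose $n\geq1$, and that the foliation $dz=0$ has no nonconstant rational first integral. Then $\gr_F^pH^1(X,W)=0$ for $p\leq n-1$.
\end{lemma}
{\em Proof:}
The mixed Hodge structure on $H^1(X,W)$ has weights at least $n+1$ \cite{Sa}, so a type $(p,q)$ with $p\leq n-1$ has $q\geq2$. The conjugate $\overline W\cong W^\vee$ is again of degree $n$ over $z$. It is therefore enough to show $F^2H^1(X,W)=0$.

Restriction to a dense open set is injective on $H^1$. On an affine open set, a class in $F^2$ is represented by a closed algebraic one-form $\varphi$ with values in $F^1$. If $\varphi$ has values in $F^p$ with $p\geq1$, closedness shows that its image in $\gr^p$ is proportional to $dz$. If $p<n$, we can shrink the open set and subtract the derivative of a section of $F^{p+1}$, to get values in $F^{p+1}$. We end up with
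$$
\varphi=g(z)\,(ze_1+e_2)^n\,dz
$$
in a local flat frame. Up to constant multipliers, $g$ transforms as an automorphic form of weight $n+2$. If $g\neq0$, then $z^*=z+(n+2)g/g'$ transforms in the same way as $z$. The pair $(z,z^*)$ is a rational section of the flat bundle with fiber $\pp^1\times\pp^1-\{\text{diagonal}\}$, and has rank one. This contradicts Lemma \ref{halphen}.
\eop

\section{Moduli spaces}\label{sec-moduli}

Let $M_B$ be the affine moduli space of representations $\pi_1(X)\to SL(3,\cc)$ with {\em unipotent} monodromy at infinity. Let $M_{\rm Hod}\to{\mathbb A}^1$ be the quasiprojective moduli space of semistable logarithmic $\lambda$-connections of rank three on $(\Xb,D)$, with nilpotent residues, trivial determinant and vanishing rational Chern classes. Its fibers at $0$ and $1$ are $M_{\rm Dol}$ and $M_{\rm DR}$, and $\cc^*$ acts on it by scaling. All spaces are taken reduced. We use the following results of nonabelian Hodge theory.

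\smallskip\noindent
(H1) Monodromy gives a bijection $M_{\rm DR}\to M_B$, biholomorphic on the irreducible locus. Tame harmonic bundles give a homeomorphism $M_{\rm Dol}\cong M_B$, compatible with pullback. Stable points correspond to irreducible ones, and $\cc^*$-fixed points to VHS. The Hitchin map $h$, given by the characteristic polynomial of the Higgs field, is proper. See \cite{Si1}, \cite{Mo1}, \cite{Mo2}, and for the topology \cite{BBT}, \cite{Tr}.

\smallskip\noindent
(H2) Let $C$ be a smooth curve, and fix a nilpotent Jordan type at each puncture. Let $\Zz\to{\mathbb A}^1$ be the smooth moduli space of stable logarithmic $\lambda$-connections with trivial determinant and residues of these types. Its fiber $\Zz_0$ is hyperk\"ahler, with holomorphic symplectic form of weight one. The space $\Zz$ is its twistor family over ${\mathbb A}^1$, trivialized as $\Zz_0\times\cc$ by the sections $(\bar\partial+\lambda\theta^\dagger,\lambda\partial+\theta)$. See \cite[Theorems 0.1, 0.2, Remark 2.2]{BB} together with \cite{Bq}, and for the family in $\lambda$, \cite[\S4]{Si3} and \cite{Mo2}.

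\smallskip
We identify $M_B$ and $M_{\rm Dol}$ as topological spaces.

\begin{lemma}\label{top}
{\rm (a)} If a subset is Zariski closed for both algebraic structures, then so is each of its irreducible components.

{\rm (b)} If a closed subvariety $Z\subset M_B$ contains a complete subvariety of $M_{\rm Dol}$ of dimension $e$, then $2e\leq\dim Z$.
\end{lemma}
{\em Proof:}
The irreducible components of a variety are the closures of the connected components of the locus where it is a topological manifold. This gives (a). In (b), the fundamental class is nonzero in the homology of the quasiprojective variety $M_{\rm Dol}$, hence in $H_{2e}(Z,\qq)$. But $Z$ is affine.
\eop

An {\em essential component} will be an irreducible component $M\subset M_B$ of positive dimension which contains an essential point. From now on $M$ carries its Dolbeault structure unless we say otherwise, and $\widetilde M$ is its normalization. Let $\Mm$ be the normalization of the closure in $M_{\rm Hod}$ of the $\cc^*$-orbit of the corresponding component of $M_{\rm DR}$.

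Call a point of $M$ {\em regular} if it is irreducible, has the generic Jordan types at infinity, and is a smooth point of $M$ for the Betti structure. The regular essential points form a dense Zariski open set for that structure.

\begin{lemma}\label{regular}
At a regular point, $\widetilde M$ is smooth and hyperk\"ahler, with symplectic form of weight one. The point has a unique lift to $\Mm$. There $\Mm$ is smooth, and $\lambda$ is a submersion with zero fiber $\widetilde M$.
\end{lemma}
{\em Proof:}
Restrict to a general complete intersection curve $C$. Since $\pi_1(C)\to\pi_1(X)$ is onto, this embeds $M$ for the Betti structure. The image $M'=M\cap\Zz_0$ is analytic for two of the complex structures, so it is a hyperk\"ahler submanifold at regular points.

The flat connections attached to a harmonic bundle on $X$ are defined on $X$, and by continuity they stay in the same component. Comparing dimensions, the closure in $\Zz$ of the $\cc^*$-orbit of the de Rham component is $M'\times\cc$. Restriction to $C$ is injective for each $\lambda$, by (H1). Zariski's main theorem now transfers the assertions to the normalizations.
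\eop

\section{The Higgs field of an essential representation}\label{sec-higgs}

Let $(\Ee,\theta)$ be the Higgs bundle of an essential point $\rho\in M_B$.

\subsection{The nilpotent case}

\begin{proposition}\label{nilpotent}
If $\theta$ is nilpotent, then $\rho$ is a VHS.
\end{proposition}
{\em Proof:}
Assume $\theta\neq0$. At a general point, the values of $\theta$ form a linear space of commuting nilpotent matrices. Either it contains a regular nilpotent, or all its elements have rank at most one, and so have a common kernel or a common image.

Suppose first that it is a two-dimensional space of matrices of rank at most one. After dualizing if necessary, they have a common kernel $K$, and $\theta:\Ee/K\to K\otimes\Omega^1$ has two pointwise independent components $\theta_1,\theta_2$. Let $\sigma_1,\sigma_2$ be the $(1,0)$-forms which make up the second fundamental form of $K$ for the harmonic metric. The $\End(K)$-component of the equation $\partial\theta=0$ says $\theta_a\wedge\sigma_b=0$ for all $a,b$. Hence $\sigma=0$. The orthogonal projector onto $K$ is then holomorphic and bounded, so it extends everywhere. It gives the Hodge decomposition.

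We show that the remaining cases do not occur. In these, there is a flag $I\subset K\subset\Ee$ of ranks one and two, lowered by $\theta$. It is either the flag of the regular nilpotent, or consists of the image and the kernel of the single rank one value of $\theta$. After blowing up and shrinking $X$, we may assume that these are subbundles. Put $Q=\Ee/K$. We form a system of Hodge bundles $\Ee_0$ from a filtration of $\Ee$.

In the regular case take $\Ee_0=I\oplus K/I\oplus Q$. In the rank one case put $d=\deg(K/I)$, and take
$$
K\oplus Q\ \ (d>0),\qquad I\oplus\Ee/I\ \ (d<0),\qquad (I\oplus Q)\oplus K/I\ \ (d=0).
$$
In the last of these, give $I$, $K/I$, $Q$ the Hodge indices $-\frac12,0,\frac12$. Stability can be tested on graded subsheaves. For example when $d>0$, the proper saturated invariant ones are subsheaves of $K$, which have negative degree since $\Ee$ is stable, and $I\oplus Q$, of degree $-d$. In this way one finds that $\Ee_0$ is stable, except for $d=0$ where it is polystable. Its Chern classes vanish. So it comes from a VHS $V_0$, whose Higgs field defines a foliation of codimension one.

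Suppose that this foliation has a nonconstant rational first integral. On a curve in a general fiber, the Higgs field of $\Ee_0$ vanishes, so its graded pieces have degree zero. Then $(\Ee,\theta)$ is not stable on such a curve, contrary to Lemma \ref{factor}(b).

Suppose that it has none. By Lemma \ref{halphen}, $V_0$ is not Zariski-dense. Its Higgs field takes values in the Lie algebra of its algebraic monodromy group, so the identity component of that group is not a torus. If $V_0$ is irreducible, this component is therefore $SO(3)$; we are then in the regular case, and $V_0$ has degree two over its period map. Otherwise $d=0$, and $V_0$ is the sum of a unitary character and a VHS of degree one. In both cases $\End(V_0)$ is a sum of trivial factors and of VHS of degrees $1$, $2$ or $4$, with Hodge indices centered at zero.

By Lemma \ref{vanishing} and degeneration of the Hodge spectral sequence, the logarithmic Higgs complex of $\End(\Ee_0)$ has no first hypercohomology in negative indices. This negative part is the nilpotent differential graded Lie algebra which governs filtered Higgs bundles with associated graded $\Ee_0$. Hence $(\Ee,\theta)\cong\Ee_0$, contradicting Zariski density.
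\eop

\subsection{The spectral forms}

Choose a smooth projective $Y\to\Xb$, generically finite, on which $\theta$ has single-valued eigenforms $\alpha_1,\alpha_2,\alpha_3$ and the inverse image of $D$ has normal crossings. The $\alpha_i$ are sections of the pullback of $\Omega^1(\log D)$, with sum zero.

Write $\alpha_i=\sum a_l\,dz_l/z_l+\sum b_l\,dw_l$ in coordinates on $\Xb$. Nilpotence of the residues says that $a_l$ vanishes wherever $z_l$ does. Since $z_l$ is locally a monomial on $Y$, the term $a_l\,dz_l/z_l$ is holomorphic, and pulls back to zero on any variety mapping into $z_l=0$. Thus:

\smallskip\noindent
$(*)$ {\em The $\alpha_i$ are holomorphic on $Y$. The pullback of $\alpha_i$ to a smooth variety $T\to Y$ depends only on the resulting map from $T$ to the total space of $\Omega^1_{\Xb}(\log D)$.}

\begin{proposition}\label{ranktwo}
If $\theta$ is not nilpotent, then $\alpha_1\wedge\alpha_2\neq0$. In other words, the three eigenforms are generically not collinear.
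\end{proposition}
{\em Proof:}
Suppose they are pointwise proportional. One of them, say $\alpha_3$, differs from the other two. Let $\pi$ be its spectral projector, a rational endomorphism of the pullback of $\Ee$. Along a polar divisor $Z$ of $\pi$, the form $\alpha_3$ coincides with some other $\alpha_j$. By $(*)$, the closed form $\alpha_3-\alpha_j$ pulls back to zero on $Z$. Near a general point it is therefore $d(t^m)$, with $t$ an equation of $Z$. Every $\alpha_i$ is then a multiple of $dt$, and pulls back to zero on $Z$.

It follows that the polar divisors generate a proper abelian subvariety of ${\rm Alb}(Y)$. The map $g$ from $Y$ to the quotient is nonconstant and contracts them. The inverse image of a general hyperplane section of $g(Y)$ misses them, so $\pi$ is regular there and $\rho$ is reducible there. If $g(Y)$ is a curve this contradicts Lemma \ref{factor}. Otherwise it contradicts the Bertini theorem for fundamental groups \cite[Theorem 1.1]{FL}.
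\eop

\subsection{The spectral variety}

Suppose $\theta$ is not nilpotent. Let $\Aa$ be the sheaf of endomorphisms of $\Ee$ commuting with $\theta$, and put $\Sigma=\Spec\Aa$. This is a reduced connected triple covering of $\Xb$, with three maps $s_i:Y\to\Sigma$. Let $J$ be the identity component of the kernel of the norm $\Pic(\Sigma)\to\Pic(\Xb)$.

For $L\in J$, the Higgs bundle $(\Ee\otimes_\Aa L,\theta)$ is locally isomorphic to $(\Ee,\theta)$. It is stable, since its saturated invariant subsheaves are given by sums of eigenlines and their degrees have not changed. It determines $L$, as the sheaf of Higgs morphisms from $\Ee$. So $J$ maps injectively to a fiber of $h$.

\begin{proposition}\label{prym}
Let $M$ be an essential component, $B=h(M)$ and $k=\dim B$. Then $\dim M=2k$. At a very general point of $M$, the group $J$ is an abelian variety of dimension $k$, and $(s_i^*):J\to\Pic^0(Y)^3$ has finite kernel. Its image corresponds to a Hodge structure $W\subset H^1(Y,\qq)^3$ such that $W^{1,0}$ is the space of derivatives of $(\alpha_1,\alpha_2,\alpha_3)$ along $B$.
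\end{proposition}
{\em Proof:}
Let $e$ be the dimension of the general fiber of $h$ on $M$. Lemma \ref{top} gives $2e\leq\dim M=e+k$. In particular $k\geq1$, and the general point is not nilpotent. It lies on only one component of $M_B$, so $\dim J\leq e\leq k$.

Define $W$ to be the space of triples with sum zero in the image of $H^1(\Sigma,\qq)$. Exponentiating real classes gives flat line bundles on $\Sigma$ which belong to $J$. So the image of $J$ contains the abelian variety attached to $W$, and $\dim W^{1,0}\leq\dim J$.

By degeneration of the weight spectral sequence \cite[\S8]{De}, a class in $H^1(Y\sqcup Y\sqcup Y)$ comes from $\Sigma$ if its two pullbacks agree on a resolution of the fiber product over $\Sigma$. By $(*)$ this holds for $\alpha=(\alpha_i)$. Thus $\alpha\in W_\cc$.

Over a small general ball in $B$, the varieties $Y$ form a smooth family, with relative normal crossings over $D$. The class of $\alpha$ gives a holomorphic map from the ball to $H^1(Y,\cc)^3$. A rational subspace which contains its value at a very general point contains all its values. So the derivatives of this map lie in $W_\cc$.

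To compute them, let $f(y,b)$ be a local primitive of $\alpha_i$. Its derivative with respect to $b$, at a fixed point of $\Xb$, is $\partial_bf-\alpha_i(\xi)$, where $\xi$ is the variation of the map $Y\to\Xb$. This is holomorphic, because $\xi$ is a section of the pullback of $T(-\log D)$. Hence the derivative of the eigenform $\alpha_i$ is a holomorphic form on $Y$, and it represents the derivative of the class. As $\alpha$ determines $b$, we get an injection $T_bB\to W^{1,0}$. All our inequalities are therefore equalities.
\eop

Let $\Pp$ be a Poincar\'e bundle on $\Sigma\times J$. For $s\in\Sigma$ above $x\in\Xb$, put $\nu(s)=\Pp_s^{\otimes 3}\otimes({\rm Nm}\,\Pp)_x^{-1}$. This defines a canonical morphism $\nu:\Sigma\to\Pic^0(J)$; write $\nu_i=\nu\circ s_i$. By the proposition,
\begin{equation}\label{eta}
\alpha_i=\nu_i^*\eta\qquad(i=1,2,3)
\end{equation}
for a single holomorphic form $\eta$ on $\Pic^0(J)$. In particular the $\nu_i$ are distinct.

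\section{The dimension of an essential component}\label{sec-dim}

Let $M$ be an essential component, of dimension $2k$. Let $N=h^{-1}(0)\subset M$, with inverse image $\widetilde N\subset\widetilde M$.

\begin{lemma}\label{retraction}
The variety $\widetilde N$ is irreducible of dimension $k$, and is fixed pointwise by $\cc^*$. The limit as $t\to0$ is a morphism $p:\widetilde M\to\widetilde N$, and $(p,h):\widetilde M\to\widetilde N\times B$ is finite. A nonempty open set of points $n\in\widetilde N$ are regular and essential. For these, $C_n=p^{-1}(n)$ is a vector space of dimension $k$ on which $\cc^*$ acts with weight one.
\end{lemma}
{\em Proof:}
Every component of $N$ has dimension at least $k$. By Lemma \ref{top}(b), it has dimension $k$ and meets the set of regular essential points. By Proposition \ref{nilpotent} it is fixed pointwise.

By Sumihiro's theorem, a point $n\in\widetilde N$ has an invariant affine neighborhood $\Spec R$. Suppose $R$ had elements of negative weight. Then ${\rm Proj}(R_{\leq0})\to\Spec R_0$ would be projective and dominant, so onto. A point above $n$ would give a nontrivial orbit tending to $n$ as $t\to\infty$. Such an orbit lies in $h^{-1}(0)$, which is impossible.

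So all weights are nonnegative. These neighborhoods cover $\widetilde M$, since limits exist by properness of $h$. The maps $\Spec R\to\Spec R_0$ glue to an affine morphism $p$ onto $\widetilde N$. Then $(p,h)$ is affine and proper, hence finite. At a regular point $n$, the symplectic form pairs the tangent weights $w$ and $1-w$. So they are $0$ and $1$, each with multiplicity $k$. The last assertion follows from the theorem of Bia\l ynicki-Birula.
\eop

\begin{theorem}\label{dimtwo}
An essential component has dimension two.
\end{theorem}
{\em Proof:}
Suppose $k\geq2$. Choose $n$ regular, essential and very general, so that Proposition \ref{prym} applies at very general points of $C_n$. There is a universal family $(\Ee_\beta,\theta_\beta)$ over $\beta\in C_n$. Small $\beta$ are essential. By scaling, {\em for every $\beta\neq0$ the eigenforms of $\theta_\beta$ are generically not collinear}. If $n$ is unitary, then $\Ee_\beta=\Ee_n$ by openness of stability, and $\theta_\beta$ is linear in $\beta$ by homogeneity.

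\smallskip
{\em Step 1: a triple covering of $C_n$.}
Fix a general $x\in X$ and general tangent vectors $v,v'$ at $x$. Put $u=\theta_\beta(v)$ and $u'=\theta_\beta(v')$. Let ${\mathfrak A}$ be the saturation of the span of $1,u,u'$ in the bundle $\End(\Ee_{\beta,x})$ over $C_n$. It is a reduced graded algebra of rank three. Put $\Lambda=\Spec{\mathfrak A}$.

On a general line in $\pp(C_n)$ we have a generically bijective map
\begin{equation}\label{span}
\Oo\oplus\Oo(-1)^2\longrightarrow{\mathfrak A}.
\end{equation}
Thus $H^1({\mathfrak A})=0$ on this line, and the components of its inverse image in $\pp(\Lambda)$ are rational curves. The summands of ${\mathfrak A}$ have degree $0$ or $-1$, since ${\mathfrak A}$ is reduced. If \eqref{span} is not bijective, there is a second summand of degree zero, hence a nontrivial idempotent. By Bertini's theorem it comes from a rational idempotent on $C_n$. This has no poles, as a general line meets every divisor. So one of the following holds.

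\smallskip
(I) The algebra ${\mathfrak A}$ is free on $1,u,u'$.

(II) One of the spectral projectors at $x$ is regular on all of $C_n$.

\smallskip\noindent
The two cases exclude each other. If $n$ is not unitary, Corollary \ref{types} shows that $1,u,u'$ are independent at $\beta=0$, hence everywhere, and (I) holds. So in case (II), $n$ is unitary, and the projector, having weight zero, is independent of $\beta$.

\smallskip
{\em Step 2: over the field $\cc(C_n)$, the abelian variety $J$ is isogenous to a constant one.}
In case (I), consider the coefficients of $u$ and $u'$ in $u^2$, $uu'$ and $u'^2$. They are regular of weight one, so linear in $\beta$. By associativity they determine the multiplication table \cite{Mi}, hence the eigenvalues. As $(x,v,v')$ varies, these linear forms therefore have no common zero but $\beta=0$. On the other hand they are rational symmetric functions of the eigenvalues, that is, rational functions of $h(\beta)$. So $h$ is generically injective on $C_n$, and $(p,h)$ is birational. Thus $J$ is birational to the constant variety $\widetilde N$, and is its Albanese variety.

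In case (II), call the constant projector $\pi_3$. It is defined on a covering $Y_3$ of $\Xb$ independent of $\beta$. The eigenform $\alpha_3=\tr(\pi_3\theta_\beta)$ is linear in $\beta$. It is nonzero for $\beta\neq0$, as otherwise the eigenforms would be collinear. So the third projection is injective on $W^{1,0}$, and $s_3^*:J\to\Pic^0(Y_3)$ has finite kernel. Its image is an abelian subvariety of a constant abelian variety, hence constant.

\smallskip
{\em Step 3: all three projectors are regular.}
Compose $\nu$ with an isogeny to a constant abelian variety $A$. The result is defined on the whole family of spectral varieties over a dense open cone $C_n^\circ\subset C_n$, which does not depend on $x$. For general $x$ it gives a map $\Lambda|_{C_n^\circ}\to A$. This map is constant on each irreducible component, because of the rational curves of Step 1. It takes three different values on a general fiber, by \eqref{eta}. Hence $\Lambda$ is a disjoint union of three sections over $C_n^\circ$.

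Each divisorial component of $C_n-C_n^\circ$ contains some $\beta\neq0$, since $k\geq2$. The eigenvalues of that $\theta_\beta$ are distinct at a general $x$. So for general $x$ the three projectors are regular in codimension one, hence everywhere. We conclude that $n$ is unitary, and that all $\theta_\beta$ have the same projectors $\pi_1,\pi_2,\pi_3$.

\smallskip
{\em Step 4: the eigenlines are flat.}
Take $\Aa$ and $J$ at one very general point of $C_n$. By Step 3, every $\theta_\beta$ is a section of $\Aa\otimes\Omega^1(\log D)$. So we have Higgs bundles $(\Ee_n\otimes_\Aa L,\theta_\beta)$ for all $(L,\beta)\in J\times C_n$. For $\beta\neq0$ they are stable, because the saturated invariant subsheaves do not depend on $\beta$. The resulting map $J\times(C_n-0)\to M-N$ is proper with finite fibers, hence onto. The reducible locus of $M$ is thus compact. Being affine for the Betti structure, it is finite.

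All points of $N$ are unitary, since the general one is. As $p$ is finite on fibers of $h$, the bundle $\Ee_n\otimes_\Aa L$ is stable for $L$ in the complement $J^\circ$ of a finite set. Let $\nabla_L$ be its unitary connection, restricted to a general complete intersection curve. The local monodromy is unitary and unipotent, so trivial, and we may work on the complete curve.

A tangent vector to $J^\circ$ changes the unitary connection by $a-a^\dagger$, where the $(0,1)$-form $a$ is the harmonic representative of the Kodaira--Spencer class. So the antiholomorphic derivative of $\nabla_L$ with respect to $L$ is $-a^\dagger$. At regular points the tangent space of $M$ is quaternionic, so $a^\dagger$ lies in its weight one part. That part consists of the $\theta_\beta$, which are diagonal. Hence for $i\neq j$, and a general point $x$ of the curve, $(\pi_i\nabla_L\pi_j)(x)$ is holomorphic in $L$. This holds on a nonempty open set, and so on $J^\circ$ by real analyticity.

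We have obtained a section of $\Pp_{s_i(x)}\otimes\Pp_{s_j(x)}^{-1}$, which extends to $J$ because $k\geq2$. This line bundle lies in $\Pic^0(J)$ and is nontrivial by \eqref{eta}, so the section is zero. The eigenlines are then flat, contradicting Zariski density.
\eop

\begin{corollary}\label{cone}
For an essential component, $J$ is an elliptic curve, and $(L,t)\mapsto(\Ee\otimes_\Aa L,t\theta)$ is a bijection $J\times\cc^*\to M-N$. All points of $M-N$ are regular, and $M$ has only finitely many reducible points.
\end{corollary}
{\em Proof:}
No scalar other than $1$ permutes three noncollinear vectors with sum zero, so the map is injective. It is proper, hence onto. The Jordan types of the residues are constant on its image.

After restriction to a general curve, the map is an immersion into $\Zz_0$. Indeed $h$ detects $t$, the group $J$ injects into the Picard group of the spectral curve, and $H^1(\Aa)$ injects into the first hypercohomology of the Higgs complex. So the image is a submanifold, which gives regularity. The reducible locus is again compact and affine.
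\eop

\section{Elliptic hypergeometric systems}\label{sec-elliptic}

Let $U$ be the space of triples $(x_1,x_2,0)$ of distinct points of $E$. A {\em reflection system} is an irreducible local system $F$ on $E-\{x_1,x_2,x_3\}$ with ${\rm rank}(R_i-1)=1$, whose isomorphism class has finite orbit under $\pi_1(U)$. We do not yet assume finite monodromy. Let $\delta_i$ span the image of $R_i-1$.

Let $H\to U$ be a finite etale covering whose group fixes $F$, and $\Xx\to H$ the family of punctured curves. By Schur's lemma, $F$ extends projectively to $\Xx$. A constant tangent vector at $0$ gives a splitting of $\pi_1(\Xx)\to\pi_1(H)$ which centralizes the loop around $x_3$. Requiring it to fix $\delta_3$ gives a linear extension $\FF$, which has finite monodromy if $F$ does. Any other extension differs by a character of $\pi_1(H)$.

The sheaf $j_*F\otimes\chi$ has Euler characteristic $-3$, and no $H^0$ or $H^2$. So the $V_{F,\chi}$ form an algebraic family of rank three local systems on $H$, parametrized by $\Char(E)$.

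\subsection{Monodromy}

Fix a real linear fibration $f:E\to\rr/\zz$, whose fibers are circles in a primitive class $\gamma$. Put $z=\chi(\gamma)$. Suppose the $f(x_i)$ are distinct and $z$ is general. Then circles containing no $x_i$ have no cohomology, and the Leray spectral sequence gives
$$
V_{F,\chi}=\Phi_1\oplus\Phi_2\oplus\Phi_3 ,
$$
where $\Phi_i$ is $H^1$ of the circle through $x_i$. Comparison with a neighboring circle identifies $\Phi_i$ with the line of vanishing cycles of $F$ at $x_i$, tensored with the fiber of $\chi$ there.

For suitable $e>0$, moving $x_i$ around its circle $e$ times defines $b_i\in\pi_1(H)$, for $i=1,2$. These two elements commute. They act projectively by
\begin{equation}\label{diag}
{\rm diag}(c_1z^e,c_2,1)\quad\text{and}\quad{\rm diag}(c_3,c_4z^e,1),
\end{equation}
with constants $c_l$ independent of $\chi$. By continuity this gives the eigenvalues for all $\chi$.

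\begin{proposition}\label{big}
The map from $\Char(E)$ to the projective character variety of $H$, or of any variety dominating $H$, is finite. For $\chi$ in a dense Zariski open set, $V_{F,\chi}$ is essential.
\end{proposition}
{\em Proof:}
Applying \eqref{diag} to two independent classes $\gamma$ shows that the map is proper, hence finite.

Let $z$ be transcendental over a field of definition of $\FF$. The elements \eqref{diag} generate a group $\zz^2$ which is dense in the diagonal torus. Abelian subgroups of a hyperbolic orbicurve group are cyclic, so it only remains to prove Zariski density.

If it fails, the identity component of the monodromy group is a proper subgroup of maximal rank. It then preserves a line or a plane. Over each chamber of the universal covering of $U$ where the $f(x_i)$ are distinct, this flat subspace is $\bigoplus_{i\in I}\Phi_i$ for a nonempty proper subset $I\subset\{1,2,3\}$.

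Consider a wall, where say $x_1$ and $x_2$ lie on the same circle $\ell$. Put $G=(j_*F\otimes\chi)|_\ell$. Let $G\subset G_i^\pm$ be the sheaves obtained by diverting $\ell$ above or below $x_i$. Let $L_i^\pm$ be the kernel of $H^1(\ell,G)\to H^1(\ell,G_i^\pm)$, which is a line. Diverting at both points gives a local system without cohomology. So $H^1(\ell,G)=L_1^\epsilon\oplus L_2^{\epsilon'}$ for all signs $\epsilon,\epsilon'$. On one side of the wall $(\Phi_1,\Phi_2)=(L_1^-,L_2^+)$, and on the other $(\Phi_1,\Phi_2)=(L_1^+,L_2^-)$. It follows that $I$ is the same in all chambers. It also follows that $L_1^+=L_1^-$ if $1\in I$ and $2\notin I$.

Suitable generators of $L_1^+$ and $L_1^-$ differ by the class supported at a point just after $x_1$, with coefficient $\delta_1$. If $L_1^+=L_1^-$, this class vanishes in $H^1(\ell,G_1^-)$. So $G_1^-$ has a section with jump $\delta_1$ at that point. This says
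$$
(R_2-1)\,T\,(1-zA)^{-1}\delta_1=0,
$$
where $A$ is the monodromy of $F$ around the diverted circle and $T$ is transport from $x_1$ to $x_2$ along $\ell$. This is an identity in $z$, and $z=0$ gives $(R_2-1)T\delta_1=0$. Any simple arc between two of the points can be brought to such a position by moving the points. Hence
\begin{equation}\label{orth}
(R_j-1)\,T_c\,\delta_i=0\qquad(i\in I,\ j\notin I)
\end{equation}
for every simple arc $c$ from $x_i$ to $x_j$.

We extend \eqref{orth} to all paths by induction on the number of self-crossings. Write $c=c_1c_2c_3$, where $c_2$ is the loop based at the last crossing met. The path $c_1c_3$ has fewer crossings, so $R_j$ fixes $T_{c_1c_3}\delta_i$. Therefore, pushing the earlier strand along $c_3$ and across $x_j$ does not change $T_c\delta_i$. This move removes the crossing, and completes the induction.

The transports of $\delta_i$ now span a nonzero subsystem of $F$ on which $R_j$ is trivial. This contradicts irreducibility.
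\eop

\subsection{Behavior at infinity}

Moving $x_i$ around $\gamma$ multiplies the value of $\det F$ on a dual loop by $(\det R_i)^{\pm1}$. So the $\det R_i$ are roots of unity. After twisting $F$ by an element of $\Char(E)$, passing to a finite covering of $H$, and twisting by a character of $\pi_1(H)$, we may assume that $\det\FF$ has finite order. We then call $\FF$ {\em normalized}.

\begin{lemma}\label{qu}
If $\FF$ is normalized, then $\FF$ and all $V_{F,\chi}$ are quasi-unipotent at infinity.
\end{lemma}
{\em Proof:}
Restrict to a punctured disk going to infinity in $H$. After base change, take a semistable model of the pointed curves with smooth total space. For a component $v$ of the special fiber, let $g_v$ be the monodromy around it. It commutes with the monodromy of the corresponding piece of the nearby fiber. At a node joining $v$ to $w$, the boundary loop of that piece acts by $g_wg_v^{-1}$. It suffices to show that the $g_v$ are quasi-unipotent.

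Let $\mu:\cc^*\to\qq$ be any homomorphism. Let $H_v$ act by $\mu(a)$ on the generalized $a$-eigenspace of $g_v$. On each eigenspace of $H_v$, the determinants of the boundary loops have product one. The reflections contribute roots of unity, so $\sum_w\tr(H_v(H_w-H_v))=0$, the sum being over the nodes on $v$. Summing over $v$ gives
$$
\sum_{\rm nodes}\tr\big((H_v-H_w)^2\big)=0 .
$$
Each $H_v-H_w$ is semisimple with rational eigenvalues, so it vanishes. The $H_v$ then glue to an endomorphism of $F$. It is scalar and has trace zero, so it is zero. As $\mu$ was arbitrary, the eigenvalues of $g_v$ are roots of unity.

The assertion for $V_{F,\chi}$ follows, since direct images preserve quasi-unipotence \cite{Ka}.
\eop

\section{The Fourier transform}\label{sec-fourier}

Let $J$ be an elliptic curve and $E=\Pic^0(J)$. The moduli space $E^\natural$ of rank one connections on $E$ is the nontrivial $\Oo_J$-torsor over $J$. It is analytically isomorphic to $\Char(E)$. The theorem of Laumon and Rothstein \cite{La}, \cite{Ro} says that de Rham cohomology twisted by the universal connection is an equivalence from the bounded derived category of coherent $\Dd_E$-modules to that of coherent sheaves on $E^\natural$. It holds relative to a base, and exchanges translation on $E$ with tensor product by $\Pic^0(J)$.

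\subsection{The de Rham surface}

Let $M$ be an essential component, and $J$ as in Corollary \ref{cone}.

\begin{lemma}\label{ruled}
An invariant open subset of $\Mm$ has for geometric quotient a $\pp^1$-bundle $S\to J$, in which $\lambda=0$ is the section $J=(M-N)/\cc^*$. This section has trivial normal bundle, and $S-J\cong E^\natural$.
\end{lemma}
{\em Proof:}
At a general point of $N$, the tangent weights of $\Mm$ are $0,1,1$. Let $N'$ be the complete fixed curve through this point. The general orbit in $\Mm$ has its limit in $N'$. So any invariant affine open set meeting $N'$ has only nonnegative weights. These sets glue to the spectrum of a graded algebra over $N'$. Its ${\rm Proj}$ is a normal projective surface $S\to N'$, with general fiber $\pp^1$.

By Lemma \ref{regular} and Corollary \ref{cone}, $J$ lies in the smooth locus of $S$ and is a connected component of $\lambda=0$. The general fiber meets $\lambda=0$ once, so $J$ is a section. Its conormal bundle is trivialized by $d\lambda/t$.

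A power of $\lambda$ defines a relatively ample divisor $aJ+Z$, with $Z$ effective, vertical and disjoint from $J$. Then $(aJ+Z)\cdot Z=Z^2\leq0$, which forces $Z=0$. So $J$ is relatively ample of degree one, and $S$ is a $\pp^1$-bundle. Its open part $S-J$ is an $\Oo_J$-torsor. It has a holomorphic map with finite fibers to the affine variety $M_B$, so it contains no complete curve. The torsor is therefore nontrivial.
\eop

\begin{theorem}\label{mellin}
Let $M$ be an essential component. There are a reflection system $F$, a dominant generically finite map $Y_0\to X$ and a dominant map $Y_0\to H$, such that every essential point of $M$ is projectively isomorphic on $Y_0$ to some $V_{F,\chi}$. A dense Zariski open set of characters $\chi$ occurs.
\end{theorem}
{\em Proof:}
All but finitely many points of $S$ are stable, and their complement has trivial Brauer group. So there is a universal family away from a finite set. Extend it reflexively to a sheaf $\Vv$ on $X\times S$. It has a flat connection in the direction of $X$, with a simple pole along $X\times J$.

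After twisting by a line bundle pulled back from $J$, we may assume that $\Vv|_{X\times J}=\Ee\otimes_\Aa\Pp$, with $\Pp$ of degree zero along $J$. Define $x_i:Y\to E$ by $x_i(y)=\Pp_{s_i(y)}$. By \eqref{eta} and Proposition \ref{ranktwo}, the map $(x_1-x_3,x_2-x_3):Y\to E^2$ is dominant. Pull back to a dense open set $Y_0\subset Y$ where the eigenforms are distinct and the $x_i$ are distinct. We shrink $Y_0$ further when needed. The restriction of $\Vv$ to $\{y\}\times J$ is the sum of the three line bundles $x_i(y)$.

Let ${\mathcal Q}$ be the Poincar\'e bundle on $E\times J$, pulled back to $E\times S$. Its universal connection along $E$ has a simple pole along $E\times J$, with nowhere vanishing polar part. Let $q:Y_0\times E\times S\to Y_0\times E$ be the projection. The inverse Fourier transform of $\Vv|_{Y_0\times E^\natural}$ is a complex of $\Dd_{Y_0\times E}$-modules. Its cohomology sheaves are the direct limits of
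$$
\Gg^a_m=R^aq_*\big(\Vv(mJ)\otimes{\mathcal Q}^{-1}\big).
$$
The direct image of $\Vv(mJ)\otimes{\mathcal Q}^{-1}|_J$ is concentrated in degree one. It is a sum of line bundles on the three graphs of the $x_i$. By the long exact sequence and noetherianity, $\Gg^0_m$ and $\Gg^2_m$ are stationary for large $m$, and $\Gg^1_m/\Gg^1_{m-1}$ is that sum of line bundles.

Thus the limits $\Gg^0$ and $\Gg^2$ are flat vector bundles. On the limit $\Gg^1$, vector fields raise $m$ by at most one. The translation field of $E$ induces isomorphisms between successive quotients for large $m$. So the $\Gg^1_m$ form a good filtration, and $\Gg^1$ is holonomic. Its characteristic cycle is a multiple of the zero section, plus the conormal bundles of the three graphs, each with multiplicity one.

Pass to the associated perverse sheaves. A local system on $E$ has no cohomology after twisting by a general $\chi$. By Fourier inversion, for general $\chi$ the local system of $\Vv|_{Y_0\times\{\chi\}}$ is the direct image of ${\rm DR}(\Gg^1)\otimes\chi$. Each composition factor of ${\rm DR}(\Gg^1)$ contributes a subquotient, whose rank is the number of graphs in its characteristic cycle. By irreducibility, one factor accounts for all three graphs.

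The support of this factor is irreducible, so it is all of $Y_0\times E$. The factor is thus the intermediate extension of an irreducible local system on the complement of the graphs, with ${\rm rank}(R_i-1)=1$. Its restriction $F$ to a fiber is semisimple, and the isotypic parts are permuted transitively by $\pi_1(Y_0)$. There is only one such part, since the direct image stays irreducible on finite coverings. It has multiplicity one, since $R_i-1$ has rank one. So $F$ is irreducible.

Translating the fibers by $-x_3$ changes the direct image only by a character. The class of $F$ is fixed by the image of $\pi_1(Y_0)$ in $\pi_1(U)$, which has finite index. So $F$ is a reflection system, and $Y_0\to U$ lifts to the covering $H$ defined by its stabilizer. This proves the theorem for general points of $M$. It follows for all essential points, because the image of $\Char(E)$ is closed by Proposition \ref{big}.
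\eop

\subsection{Rigidity of reflection systems}

Fix $H$, a rank $r$ and a bound for the order of the determinant. Let $\Tt$ be the set of all normalized $\FF$ on $\Xx$ with these data. It is a constructible subset of a character variety, stable under ${\rm Aut}(\cc)$.

\begin{proposition}\label{unitary}
The set $\Tt$ is finite, and its members are rigid. Their restrictions $F$ to a fiber are unitary.
\end{proposition}
{\em Proof:}
Suppose $\Tt$ contains an irreducible curve. Consider all the $V_{F,\chi}$ with $\FF$ on this curve. By Lemma \ref{qu}, their eigenvalues at infinity are constant roots of unity. After finite coverings of $H$ and of the parameter variety, we can twist them into a family in $SL(3,\cc)$ with unipotent local monodromy. This family lies in one essential component. By Theorem \ref{dimtwo} and Proposition \ref{big}, each single $\FF$ fills the component as $\chi$ varies.

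Take $\FF$ and $\FF'$ on the curve. The pairs $(\chi,\chi')$ for which $V_{F,\chi}$ and $V_{F',\chi'}$ have the same projective character contain an irreducible surface, finite over both factors. Compare the pairs \eqref{diag} along this surface. The eigenvalue ratios which stay constant determine the numbering of the eigenlines. So $\chi'(\gamma)/\chi(\gamma)$ is constant for each $\gamma$. After twisting $F'$, we may assume that $\pp V_{F,\chi}\cong\pp V_{F',\chi}$ for general $\chi$.

The Gauss--Manin connections are algebraic families over $E^\natural$. The isomorphism is unique, so it depends rationally on $\chi\in E^\natural$. It extends wherever the local systems are irreducible, because conjugation acts properly on irreducible representations. By Corollary \ref{cone} this leaves out only finitely many points.

Take the fiber at a general point of $H$. The Fourier transforms of $j_*F$ and $j_*F'$ are vector bundles on the surface $E^\natural$, and we have shown that they differ by a line bundle. Analytically both are algebraic bundles on the torus $\Char(E)$, so they have $c_1=0$. The line bundle therefore comes from $\Pic^0(J)$, and $j_*F'$ is a translate of $j_*F$. Three general points have no translation symmetry, so $F'\cong F$.

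Thus the original $F'$ is a twist of $F$. The bound on the determinant allows finitely many twists, and finitely many extensions of each to $\Xx$. This contradiction proves finiteness, and rigidity follows.

A rigid quasi-unipotent local system is a VHS \cite[Chapter 10]{Mo1}. Suppose that $F$ is not unitary, so that the extreme Hodge indices $a\leq b$ of $\FF$ are different. Choose a unitary $\chi$ for which $V_{F,\chi}$ is essential; unitary characters are Zariski-dense. Then $V_{F,\chi}$ is a VHS, whose part of index $b+1$ is the space of holomorphic $L^2$ one-forms with values in the top Hodge bundle of $F\otimes\chi$ \cite{Zu}, \cite{Sa}.

That bundle has positive parabolic degree, by stability. Its $L^2$ extension has at least that degree. On an elliptic curve, it therefore has a section. So the index $b+1$ occurs in $V_{F,\chi}$. By duality the index $a$ also occurs. They differ by at least two, contrary to Corollary \ref{types}.
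\eop

\section{Integrality}\label{sec-int}

We recall the method of Esnault and Groechenig \cite{EG}. Spread a smooth variety $X$, its compactification and finitely many auxiliary varieties and maps over a smooth $\zz$-scheme. Let $s$ be a closed point of characteristic $p$. Lifting $s$ to a generic Witt vector point gives a surjective specialization map from the etale fundamental group of $X$ to the tame fundamental group of $X_{\bar s}$.

Fix $\iota:\cc\cong\overline\qq_\ell$ with $\ell\neq p$. Say that an irreducible local system {\em descends at $(s,\iota)$} if it comes by specialization from a tame lisse sheaf with finite order determinant on $X_s$, after finite extension of $k(s)$. Its image is then $\iota$-adically bounded. We use two facts.

\smallskip\noindent
(C1) Given finitely many rigid irreducible quasi-unipotent local systems with finite order determinant, there is an $\iota$ such that they descend for all $s$ in a dense open set. This is \cite[Theorem 4]{Si2} and \cite[\S3]{EG}; that part of the argument uses only that the points are isolated.

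\smallskip\noindent
(C2) Given $\iota':\cc\cong\overline\qq_{\ell'}$ with $\ell'\neq p$, such a sheaf has a tame companion with the same complex Frobenius traces \cite{Dr}. Passage to companions commutes with tensor operations and restriction. It preserves geometric irreducibility and the Jordan form of local monodromy, and is injective on geometric isomorphism classes. See \cite[\S4]{EG}.

\smallskip
We view the companion again as a complex local system on $X$. Suppose that a finite set as in (C1) has the following property: for every $\iota'$ there is an $s$ at which the companions of its members belong to the set. Then they permute it, so every member is $\iota'$-adically bounded for every $\iota'$. Hence {\em all members have algebraic integer traces}.

\begin{theorem}\label{finite}
Every reflection system has finite monodromy after twisting by an element of $\Char(E)$.
\end{theorem}
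{\em Proof:}
The conditions defining the finite set $\Tt$ of Proposition \ref{unitary} are preserved by companions. So its members are integral. A normalized $F$ is thus defined over a ring of algebraic integers, and all its conjugates are unitary. Its image is discrete in a compact group.
\eop

From now on we take $\FF$ finite in Theorem \ref{mellin}.

\begin{lemma}\label{torsion}
Let $M$ be an essential component. The following holds for all $s$ in a dense open set, and all $\iota$. If an essential point $\rho\in M$ descends at $(s,\iota)$, then its character $\chi$ has finite order, and its companions are projectively isomorphic to $\rho$.
\end{lemma}
{\em Proof:}
Include $E$, $Y_0\to H$ and the finite covering which defines $\FF$ among the auxiliary data. Let $m$ bound the size of the fibers of $\chi\mapsto\pp V_{F,\chi}|_{Y_0}$, and assume $p>m+1$.

Since $\rho$ is bounded, \eqref{diag} shows that $\chi$ takes unit values. So it is a continuous character of the Tate module of $E$. The Galois group of a finite unramified extension of $\qq_p$ fixes $\rho$. Hence a subgroup of index at most $m$ fixes $\chi$.

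Inertia acts on the connected part of $E[p]$ through a fundamental character, of order $p-1$ or $p^2-1$ \cite[\S1.11]{Se}. So a subgroup of index at most $m$ has no coinvariants on the connected part of the $p$-adic Tate module. It follows that $\chi$ factors through $\pi_1(E_{\bar s})$. It is fixed there by a power of Frobenius, so it has finite order.

Now $\FF\otimes\chi$ is a finite tame local system on the special fiber, and $V_{F,\chi}$ specializes to its direct image. By the trace formula, the complex Frobenius traces of this direct image do not depend on $\iota$. So $V_{F,\chi}$ is its own companion. A companion of $\rho$ is therefore projectively isomorphic to $\rho$ on $Y_0$. Finally, two Zariski-dense projective representations which agree on a subgroup of finite index are equal.
\eop

\begin{theorem}\label{integral}
An isolated essential point of $M_B$ is integral.
\end{theorem}
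{\em Proof:}
Apply the criterion to the finite set of such points. Include the curves of Lemma \ref{factor}(c) among the auxiliary data. A rank three representation is projectively Zariski-dense exactly when all its symmetric powers are irreducible. So the companion $\rho'$ of an isolated essential point $\rho$ is an essential point of $M_B$.

There are finitely many essential components, so we can choose $s$ satisfying Lemma \ref{torsion} for all of them. If $\rho'$ lay on one of them, its companion $\rho$ would be its twist by a cubic character trivial at infinity. Such a twist is an automorphism of $M_B$, so $\rho$ would not be isolated. Hence $\rho'$ is isolated.
\eop

\section{Classification}\label{sec-classif}

Let $\rho:\pi_1(X)\to SL(3,\cc)$ be essential and quasi-unipotent at infinity.

\begin{lemma}\label{shimura}
Suppose that, after a dominant generically finite pullback, $\rho$ is projectively isomorphic to an integral local system all of whose conjugates are VHS. Then $\rho$ falls under case {\rm (2)}. In particular this holds in case {\rm (3)} when $\chi$ has finite order.
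\end{lemma}
{\em Proof:}
The ratios of eigenvalues of each $\rho(\gamma)$ are algebraic units, and the determinant is one. So $\rho$ is integral. Scaling the Higgs field of a conjugate of $\rho$ does not move its projective restriction to a subgroup of finite index. By Zariski density and continuity it does not move the conjugate either, which is therefore a VHS. By Corollary \ref{types}, all conjugates can be given Hodge types in $\{(1,0),(0,1)\}$.

This last property is the only use of the rank in the construction of \cite[\S\S9--10]{CS}; see also \cite{LS}. We recall its steps. The representation is defined on a projective module over the integers of a CM field \cite[Lemma 4.8]{Si2}. It preserves a skew-hermitian form, unique up to a totally real scalar. Weak approximation gives a scalar for which the form polarizes every nonunitary conjugate. The signs of the form then fix the Hodge types of the unitary conjugates. The result is a polarized integral VHS of weight one. Its classifying map to the ball Shimura stack is algebraic by Borel's theorem.

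If $F$ and $\chi$ are finite, then $V_{F,\chi}$ and its conjugates are direct factors of the cohomology of a family of coverings of $E$. So the hypothesis is satisfied.
\eop

{\em Proof of Theorem \ref{main}:}
We may assume that $\rho$ is essential. A neat normal subgroup of finite index in its image gives a Galois etale covering $X'\to X$ on which the local monodromy is unipotent. The pullback is an essential point of $M_B(X')$.

If this point is not isolated, Theorems \ref{mellin} and \ref{finite} give case (3). If it is isolated, it is integral by Theorem \ref{integral}. Its conjugates are isolated too, so they are fixed by $\cc^*$ and are VHS. Lemma \ref{shimura} gives case (2).
\eop

{\em Proof of Theorem \ref{second}:}
Part (a) is Proposition \ref{big} and Lemma \ref{qu}. On a finite covering of $H$, the $V_{F,\chi}$ can be twisted into $SL(3,\cc)$. Only countably many of them are integral, so the general one falls under neither (1) nor (2).

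For (b), let $Z$ be a component through $\rho$, and take $X'$ as above. Restriction to $X'$ is finite, so $\dim Z\leq2$. Near an essential point, its image is a component of the fixed locus of the deck group on $M_B(X')$. Indeed, a nearby fixed point extends projectively to $X$, and both the obstruction to lifting and the eigenvalues at infinity are locally constant. By Lemma \ref{top}(a), the image is closed for both algebraic structures.

Suppose it were a curve. It lies in an essential component $M$. Being noncompact, it has a smooth point in $M-N$, where its tangent space would be quaternionic of real dimension two. This is impossible, so $\dim Z$ is $0$ or $2$.

Now let $\rho$ be rigid. If it is isolated on $X'$, we have seen that (2) holds. Otherwise, it descends by (C1), so $\chi$ has finite order by Lemma \ref{torsion}. Again (2) holds, by Lemma \ref{shimura}.

For (c), the quasi-unipotent representations are Zariski-dense in the whole representation variety, by Esnault and Kerz \cite{EK}. Being essential is open, so we may assume that $\rho$ is quasi-unipotent. Take $Z$ as in (b). If it is a point, $\rho$ is rigid. Otherwise $Z$ is finite over an essential component for $X'$. Its essential points with $\chi$ of finite order are then Zariski-dense, and they fall under (2).
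\eop

\section{Questions}

Theorem \ref{second}(c) does not list the families along which the eigenvalues at infinity vary. Appell's system $F_1$ is one example. Replacing $E$ by the multiplicative group in \S\ref{sec-elliptic} gives further candidates. The degree argument of Proposition \ref{unitary} fails in genus zero, so one should not expect the reflection systems to be finite there. Are these the only families?

We have also not treated representations with smaller monodromy group. Nor have we decided which finite reflection systems give examples on a projective variety; this amounts to asking when all the local monodromy transformations of $V_{F,\chi}$ have finite order.

\end{document}
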